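\documentclass{amsart}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\wt}{\widetilde}

\title{Reducible surgeries on non-fibered knots}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We show that a hyperbolic knot in the 3-sphere with a reducible Dehn surgery is fibered. Consequently, the cabling conjecture holds for every non-fibered knot.
\end{abstract}

\maketitle

\section{Introduction}

Let $K$ be a non-trivial knot in $S^3$ with exterior $X$. Attaching a solid torus to $X$ so that a slope $r$ bounds a disk in it is called \emph{Dehn surgery on $K$ along $r$}, and the result is denoted by $K(r)$. The surgery is \emph{reducible} if $K(r)$ contains a sphere which bounds no ball. This happens if $K$ is a cable knot, possibly a torus knot, and $r$ is the slope of the cabling annulus. The \emph{cabling conjecture} of Gonz\'alez-Acu\~na and Short \cite{GS} states that there are no other examples.

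Scharlemann proved the conjecture for satellite knots \cite{Sc}, and the open case is that of hyperbolic knots. There it is known for alternating knots \cite{MT}, arborescent knots \cite{W1}, symmetric knots \cite{EM,HS}, knots with at most five bridges \cite{Gro}, and thin knots which are not L-space knots \cite{DY}. It is also known when $K(r)$ is an L-space \cite{Gre}, and for the families of knots all of whose non-trivial surgeries are known to carry taut foliations; see \cite{Ly,Sa}. Our main theorem needs no assumption on a diagram, a symmetry, or the bridge number.

\begin{theorem}\label{main}
If a hyperbolic knot in $S^3$ admits a reducible surgery, then it is fibered.
\end{theorem}

Torus knots are fibered, and so Theorem~\ref{main} and \cite{Sc} give the following.

\begin{corollary}
Let $K$ be a non-fibered knot in $S^3$. If $K(r)$ is reducible, then $K$ is a cable knot and $r$ is the cabling slope.
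\end{corollary}

We do not settle the conjecture for fibered hyperbolic knots.

Our approach echoes a principle used in the study of two-bridge links by Ichihara, Jong and Masai \cite{IJM}, which builds on work of Delman and Wu \cite{W2}. Their principle is that an essential branched surface with several parallel cusps around the link survives all surgeries except along the slope of the cusps. They read the cusps from a continued fraction, which a general knot does not have. We find a cusped solid torus at the bottom of a sutured hierarchy instead, and turn the cyclic order of its cusps into an order on the boundary planes of $\wt X$. This order divides $\wt X$ into levels. Given a reducing slope $r$, we tighten the levels until they behave like an essential branched surface with cusps of slope $r$. They would then survive in $S^3$, which is impossible.

Several ideas are borrowed. Ordering the ends of a tree of leaves cyclically is due to Calegari and Dunfield \cite{CD}; see also \cite{Zh}. Orders of the kind in Theorem~\ref{order} are studied in \cite{BC,Ha}, and singular foliations are built from orders in \cite{BHW}. Section~\ref{planar} is a non-linear analogue of Gabai's theorem on fillings which preserve the Thurston norm \cite{G2}. Lemma~\ref{push} adapts Novikov's argument on vanishing cycles \cite{No}, and Lemma~\ref{gram} is in the spirit of Linnell \cite{Li}.

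In Section~\ref{orders} we construct the order for non-fibered knots (Theorem~\ref{order}). In Section~\ref{planar} we show that such an order excludes reducible surgeries (Theorem~\ref{irred}). These two theorems prove Theorem~\ref{main}. The Appendix contains the proofs of two elementary lemmas.

\section{Orders from cusped solid tori}\label{orders}

From now on $K$ is hyperbolic, $G=\pi_1(X)$, and $J=\langle\mu,\lambda\rangle$ is the peripheral subgroup. The components of $\partial\wt X$ are called \emph{boundary planes}. They correspond to the cosets in $G/J$. The goal of this section is the following.

\begin{theorem}\label{order}
If $K$ is not fibered, then $G$ acts on $\R$ by increasing homeomorphisms, and there is an equivariant injection from the set of boundary planes to $\R$.
\end{theorem}

We use the terminology of \cite{G1,G2}. In this section every sutured manifold $(M,\gamma)$ is taut, lies in $S^3$, has no toral sutures, and has no $\Z^2$ in its fundamental group. Taut decompositions preserve these conditions. The groups $G$ and $\pi_1(M)$ are left-orderable or trivial \cite{BRW}.

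A \emph{wall} of a connected $M$ is a component of the preimage of $R(\gamma)=R_+\cup R_-$ in $\wt M$. We call $M$ \emph{circular} if $\pi_1(M)$ preserves a cyclic order on the walls. A disconnected $M$ is circular if its components are. A product has two walls, and so is circular. A solid torus is circular since its walls are parallel strips on a cylinder.

Suppose that a group acts on a tree, possibly with half-edges, preserving a cyclic order on the edges at each vertex. Drawing the tree in the plane, we see that:
\begin{itemize}
\item[(T)] the group preserves a cyclic order on the set of ends and half-edges, in which the two sides of each edge are intervals.
\end{itemize}
In particular, if cutting $M$ along a surface disjoint from $R(\gamma)$ gives a circular manifold, then $M$ is circular.

\subsection{Proof of Theorem~\ref{order}}
We first deduce the theorem from the next proposition, whose proof occupies the rest of the section.

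\begin{proposition}\label{circular}
Every sutured manifold as above is circular.
\end{proposition}

\begin{proof}[Proof of Theorem~\ref{order}]
Cut $X$ along a minimal genus Seifert surface $R$ to get $M$. Each $\Z^2$ in $G$ contains a loop linking $K$, so $\pi_1(M)$ contains none. By Proposition~\ref{circular} and (T), $G$ preserves a cyclic order on the ends of the oriented tree dual to the lifts of $R$. The lifts which meet the boundary plane of $J$ form a line, and $J$ fixes its upper end $\xi$. Since $M$ is not a product, each vertex has at least two upward edges. Thus $G$ does not fix $\xi$.

Realize the orbit of $\xi$ in a circle on which $G$ acts. The action lifts to $\R$ because $H^2(G;\Z)=0$. The group $\pi_1(R)$ fixes an edge of the tree, and so it fixes a point of the circle. Hence the translation number is a homomorphism on $\pi_1(R)$, and vanishes on $\lambda$. Changing the lift by a homomorphism $G\to\Z$, we make it vanish on $\mu$ too. Then $J$ fixes a lift of $\xi$ to $\R$. The stabilizer $C$ of this point is a proper subgroup, and $G/C$ has an invariant total order. In particular $C$ has infinite index.

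We use the relative Burns--Hale theorem of \cite{ADS}: $C/J$ has a $C$-invariant total order if each finitely generated $\Gamma$ with $J\subsetneq\Gamma\subset C$ has a surjection to $\Z$ which kills $J$. Such a $\Gamma$ is non-elementary and has infinite covolume. So a compact core for $\Gamma$ has a boundary component of genus at least two, in addition to the torus for $J$. Hence $b_1(\Gamma)\ge3$, and the surjection exists. The orders on $G/C$ and $C/J$ give a lexicographic order on $G/J$. Its dynamical realization is the required action.
\end{proof}

\subsection{Spinning}

\begin{lemma}\label{disk}
If decomposing $M$ along a product disk gives a circular manifold $M'$, then $M$ is circular.
\end{lemma}

\begin{proof}
Realize the walls of each component of $M'$ equivariantly as points of a circle. Each side of the disk determines two points, namely the walls containing its top and its bottom. Choose an orientation preserving homeomorphism between the circles which matches these points. Since $\pi_1(M)$ splits over the trivial group, we obtain an action of $\pi_1(M)$ on the circle and an equivariant map $p$ from the walls of $M$ to the circle.

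Each wall determines a subtree of the Bass--Serre tree. The walls in one fiber of $p$ determine disjoint subtrees, which we collapse to vertices. The edges form a free $\pi_1(M)$-set, and so have an invariant total order. By \cite{DS}, a group acting on an oriented tree and preserving a total order on the edges at each vertex preserves a total order on the vertices. So the fibers of $p$ can be ordered equivariantly. This refines $p$ to a cyclic order.
\end{proof}

Let $M'$ be obtained by a taut decomposition along a connected surface $S$, and put $\partial_\pm S=\partial S\cap R_\pm$. For each component of $R(\gamma)$ meeting $S$, take infinitely many parallel copies converging to it. Let $L$ be the oriented sum of $S$ and all these copies. Then $L\setminus S$ consists of a \emph{positive ladder} near $R_+$ and a \emph{negative ladder} near $R_-$. The ladders are divided by copies of the components of $\partial_\pm S$. We call these copies and their lifts \emph{rungs}. They have depths $0,1,2,\dots$, where $\partial_\pm S$ itself has depth $0$.

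Delete from $M$ the components of $R(\gamma)$ meeting $S$, and cut along $L$. The result $W$ is $M'$ with products attached along its sutures. In $W$, a vertical strip joins each positive rung of depth $j$ in the bottom to a positive rung of depth $j+1$ in the top. Likewise a strip joins each negative rung of depth $j+1$ in the bottom to one of depth $j$ in the top. Truncating the products expresses $W$ as an increasing union of compact sutured manifolds $W_n$. If all $W_n$ are circular, then so is $W$, by compactness of the space of cyclic orders.

Call the lifts of components of $L$ to $\wt M$ \emph{sheets}, and let $\mathcal T$ be the dual tree. A wall over a component disjoint from $S$ gives a half-edge of $\mathcal T$. Any other wall determines an end of $\mathcal T$, given by the sheets crossed by a short transversal ending on the wall. The end is upward for $R_+$ and downward for $R_-$. Two walls, or two points of their ladders, are \emph{tied} if they determine the same end. By (T):
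\begin{itemize}
\item[(S)] if $W$ is circular and no two distinct walls are tied, then $M$ is circular.
\end{itemize}
By symmetry we only discuss ties over $R_+$. A \emph{tie arc} is an arc in $S$ with ends on $\partial_+S$ whose lifts join tied rungs.

\begin{lemma}\label{ties}
\begin{enumerate}
\item A positive rung which separates two tied points of a sheet is tied to them.
\item If two lifted tie arcs end on four distinct rungs and cross an odd number of times, then the four rungs are tied.
\item If two distinct walls over $R_+$ are tied, then some lifted tie arc joins rungs of distinct walls.
\end{enumerate}
\end{lemma}

\begin{proof}
If $p,q$ are tied points of a sheet, the points $p_j,q_j$ lying $j$ steps above them are on a common sheet for every $j$.

(1) The strip above the rung separates the lift of $W$, and so separates $p_1$ from $q_1$. Its top therefore lies in their sheet and separates them there. Now repeat.

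(2) Suppose that after $j$ steps the two pairs of ends lie on one sheet, joined by paths which cross an odd number of times. Truncate $W$ along the strips through these points. Each pair spans a loop on the boundary of the universal cover, made of a bottom path, two vertical arcs and a top path. In a simply connected 3-manifold two boundary loops have even intersection number. Hence the top paths lie on one sheet and cross an odd number of times. Now use induction on $j$.

(3) Take points $p,q$ of the two ladders on a common sheet. If a negative rung of depth $0$ separates $p_j$ from $q_j$, then following strips downward gives a negative rung of depth $j$ separating $p$ from $q$. Only finitely many rungs separate $p$ from $q$. So for large $j$ a shortest path from $p_j$ to $q_j$ avoids the negative ladder. By (1) its subarcs over $S$ are tie arcs, and one of them joins rungs of distinct walls.
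\end{proof}

\begin{lemma}\label{annulus}
If decomposing $M$ along an incompressible product annulus $S$ gives a circular manifold, then $M$ is circular.
\end{lemma}

\begin{proof}
Every arc in $S$ with ends on $\partial_+S$ is homotopic into $\partial_+S$, and likewise for $\partial_-S$. So there are no ties, by Lemma~\ref{ties}(3). By (S), it suffices to show that attaching a product $Y\times I$ along one suture annulus preserves circularity.

If $Y$ has a second boundary component, the attachment is undone by product disks, and Lemma~\ref{disk} applies. This proves the lemma when both curves of $\partial S$ are non-separating in $R(\gamma)$. Otherwise $Y$ contains a non-separating curve $c$. Cutting along $c\times I$ leads to the previous situation, and the case just proved applies to $c\times I$.
\end{proof}

\subsection{Ties and horizontal surfaces}
A \emph{horizontal surface} is an incompressible surface $\Sigma$ without sphere or torus components which meets each suture annulus in its core, satisfies $\chi(\Sigma)=\chi(R_+)$, and splits $M$ into a side containing $R_+$ and a side containing $R_-$. We call $M$ \emph{prime} if one of the two sides is always a product.

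\begin{lemma}\label{prime}
Suppose that $M$ is prime, $S$ is connected, groomed and non-separating, and $M'$ is not a product. Then no two distinct walls are tied.
\end{lemma}

\begin{proof}
Assume that two walls over $R_+$ are tied. Take a maximal family $\mathfrak a$ of disjoint, non-parallel, simple tie arcs which are not homotopic into $\partial_+S$.

Every tie arc is homotopic into $\partial_+S\cup\mathfrak a$. Indeed, put it in minimal position. If it crosses a member of $\mathfrak a$, slide the crossing nearest to an end of that member off the end. This splits the arc into two arcs with fewer crossings, and they are tie arcs by Lemma~\ref{ties}(2). Self-crossings are then removed in the same way. A simple tie arc disjoint from $\mathfrak a$ is trivial or parallel to a member, by maximality.

Discard members of $\mathfrak a$ on the boundary of complementary disks. We get arcs $a_1,\dots,a_k$ with the same property such that a neighborhood $\Phi$ of $\partial_+S\cup a_1\cup\dots\cup a_k$ is $\pi_1$-injective in $S$.

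Regard $a_i$ as an arc in $R_-(M')$ with ends on the sutures. Since its ends are tied, it is the bottom of a singular product disk. By the enclosing property of the characteristic $I$-bundle \cite{JS}, the $a_i$ are the bottoms of disjoint embedded product disks $D_i$. The top of $D_i$ lies in $R_+(M')$, which consists of $S$ and pieces of $R_+$. By Lemma~\ref{ties}(1), after tightening, its subarcs in $S$ are tie arcs. So we may isotope the tops into the union of $\Phi$ and these pieces. Let $N\subset M$ be a regular neighborhood of
\[R_+\cup\Phi\cup D_1\cup\dots\cup D_k ,\]
and let $\Sigma$ be its frontier. Then $\chi(N)=\chi(R_+)-k+k$, and hence $\chi(\Sigma)=\chi(R_+)$.

Let $\Phi^+$ be the union of $\Phi$ and the positive ladder. Apart from collars of components of $R_+$ missing $S$, the manifold $N$ is homotopy equivalent to the mapping torus of the self-map of $\Phi^+$ which shifts the ladder and moves each $a_i$ across $D_i$. So a connected compact set in the preimage of this part of $N$ can be pushed upward into a single lift of a component of $\Phi^+$. Such a lift is contractible. Thus $N$ is aspherical and $\pi_1$-injective, and the edges of $\mathcal T$ met by one lift of a component of $N$ all point toward a common end.

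It follows that $\Sigma$ has no sphere component. It has no torus component either: this would be incompressible in $N$, whose components have other boundary components, and would give $\Z^2\subset\pi_1(M)$. Since $R_+$ is norm minimizing, $\Sigma$ is incompressible, and so it is a horizontal surface.

By Lemma~\ref{ties}(3), a lift of a component of $N$ contains two walls over $R_+$. So $N$ is not a product, and the other side of $\Sigma$ is one. Then $N\to M$ is a homotopy equivalence. In particular $N$ is connected, every component of $R_+$ meets $S$, and all edges of $\mathcal T$ point toward one end. Each vertex thus has a single upward edge, and so $M'$ has a single wall over $R_+(M')$. This forces $M'$ to be a product, a contradiction.
\end{proof}

\subsection{Proof of Proposition~\ref{circular}}

\begin{lemma}\label{wall}
If $M$ is connected, is not a product, and has $b_1(M)\ge2$, then it has a taut decomposition along a connected, groomed, non-separating surface whose result is not a product.
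\end{lemma}

\begin{proof}
Every non-zero $\alpha\in H^1(M;\Z)$ is dual to a groomed surface giving a taut decomposition \cite[Lemma 0.7]{G2}. If the result is not a product for some $\alpha$, then a non-separating component of that surface works. Assume that it is always a product.

Let $DM$ be the double along $R(\gamma)$, let $\theta\in H^1(DM)$ be dual to $R(\gamma)$, and let $D\alpha$ be the pull-back of $\alpha$ under the folding map. Take the surface for $\alpha$ in $M$, and the mirror image of the surface for $-\alpha$ with its coorientation reversed. Their boundaries are homologous in $R(\gamma)$. After adding copies of $R(\gamma)$, they fit together to a surface which cuts $DM$ into products. Hence $\theta+\varepsilon D\alpha$ is a fibered class for small rational $\varepsilon>0$.

By \cite{Th}, the Thurston norm is piecewise linear with respect to a rational fan, and the fibered classes fill the interiors of some top-dimensional cones. So the one-sided derivative of the norm at $\theta$ in the direction $D\alpha$ is a rational piecewise linear function of $\alpha$, linear near every non-zero rational point. As $b_1(M)\ge2$, it is linear. Thus the norm is linear on the segment joining $\theta\pm\varepsilon D\alpha$, and $\theta$ is fibered. Then the taut surface $R(\gamma)$ is a union of fibers and $M$ is a product, a contradiction.
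\end{proof}

\begin{proof}[Proof of Proposition~\ref{circular}]
Gabai's reduced complexity $c$ takes values in a well-ordered set and has the following properties \cite[Section 4]{G1}, \cite[Theorem 3.5]{FK}. If $M_0$ is a component of the result of a taut decomposition of a connected $M$ along a connected surface $S$, then $c(M_0)\le c(M)$. The inequality is strict if $M$ is reduced and not a product, and $S$ is non-separating.

By Kneser--Haken finiteness, we can cut any $M$ along horizontal surfaces until all pieces are prime. We then cut along product disks and annuli until the non-product pieces are reduced. They remain prime, because a horizontal surface in one of them extends over the other pieces; compare \cite{AZ}. By (T) and Lemmas~\ref{disk} and~\ref{annulus}, $M$ is circular if these pieces are. So a counterexample of least complexity may be taken connected, prime and reduced.

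Such an $M$ is neither a product nor a solid torus. Since $\pi_1(M)$ contains no $\Z^2$, we have $b_1(M)\ge2$. Take $S$ from Lemma~\ref{wall}. Then $c(M')<c(M)$, so $M'$ is circular. As $S$ is groomed, each product attached to $M'$ in $W_n$ has a free side, and product disks reduce $W_n$ to $M'$ and products. So $W$ is circular by Lemma~\ref{disk}. By Lemma~\ref{prime} and (S), $M$ is circular, a contradiction.
\end{proof}

\section{Constraints from planar surfaces}\label{planar}

In this section we prove the following.

\begin{theorem}\label{irred}
Suppose that $G$ acts on $\R$ by increasing homeomorphisms, with an equivariant injection from the set of boundary planes to $\R$. Then $K$ has no reducible surgery.
\end{theorem}

We write $T_v$ for the boundary plane sent to $v\in\R$, and $\mu_v$ for the meridian in its stabilizer. Homology has real coefficients.

\subsection{Proof of Theorem~\ref{irred}}
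A \emph{level function} for a triangulation of $X$ assigns a real number to each open simplex of $\wt X$, equivariantly. We require that $T_v$ has level $v$, and that the level of a simplex is at most the levels of its faces. Then the sets $X_{\ge c}$ and $X_{>c}$ of points of level $\ge c$ and $>c$ are subcomplexes of $\wt X$. We define $X_{\le c}$ and $X_{<c}$ similarly. The next proposition, proved in later subsections, plays the role of a branched surface with non-meridional cusps.

\begin{proposition}\label{cusps}
If $K$ has a reducible surgery, then there is a level function with the following property. For every $T_v$ and every $k\ne0$, no path in $X_{>v}$, and no path in $X_{<v}$, joins a point to its image under $\mu_v^k$.
\end{proposition}

We also need an index count. Let $F$ be a triangulated compact connected planar surface with at least two boundary circles, and let $\pi_1(F)$ act on $\R$ by increasing homeomorphisms. Let $f$ be a non-constant equivariant function from the vertices of the universal cover $\wt F$ to $[-\infty,\infty)$, constant on each boundary line.

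A \emph{pit} is a bounded component of the subcomplex spanned by some set $\{f\le c\}$. A \emph{peak} is defined likewise from $\{f\ge c\}$. A \emph{plateau} is a component of the subcomplex of $F$ formed by the simplices on whose lifts $f$ is constant. It is \emph{extreme} if it contains a boundary circle, its regular neighborhood becomes a disk when the boundary circles in it are capped, and the vertices adjacent to its lift are all higher or all lower.

\begin{lemma}\label{index}
\begin{enumerate}
\item If there are no pits and no peaks, then there are at least two extreme plateaus.
\item Suppose that $f$ is finite, and differs at the two ends of every lift of a simple arc joining distinct boundary circles. Then at least two boundary circles have the following property. If a lift has value $v$ and stabilizer $\langle g\rangle$, then some vertex $p$ is joined to $gp$ by an edge path on which $f>v$, or by one on which $f<v$.
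\end{enumerate}
\end{lemma}

\begin{lemma}\label{gram}
Let $E$ be a free $G$-set with finitely many orbits and an invariant total order. Let $(u_e)_{e\in E}$ be an equivariant family in $\ell^2(E)$, where $u_e$ is $\pm e$ plus a combination of larger elements. Then the $u_e$ span a dense subspace.
\end{lemma}

Both lemmas are proved in the Appendix.

\begin{proof}[Proof of Theorem~\ref{irred}]
Assume that $K$ has a reducible surgery, and take the level function of Proposition~\ref{cusps}. The meridian normally generates $G$. So there is a map $(F,\partial F)\to(X,\partial X)$ of a planar surface which sends one boundary circle to an element of $J\setminus\langle\mu\rangle$, and the others to powers of $\mu$. Choose it with the fewest boundary circles. There are at least two, and the powers are non-zero. No simple arc joining distinct boundary circles maps to a path homotopic into $\partial X$, since cutting along it would merge the two circles.

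Make the map simplicial into the barycentric subdivision of $X$, and let $f$ be the pull-back of the levels. Lemma~\ref{index}(2) gives two boundary circles, and one of them maps to a power of $\mu$. The edge path for this circle contradicts Proposition~\ref{cusps}.
\end{proof}

\subsection{Lowering the arcs}
From now on $K(r)$ is reducible. Then $X$ contains an incompressible and $\partial$-incompressible planar surface $Q$ of slope $r$. By thin position \cite[Lemma 4.4]{G3}, there is a planar surface $P\subset X$ with non-empty meridional boundary, transverse to $Q$, such that every arc of $P\cap Q$ is essential in $Q$. We remove by isotopy the circles of $P\cap Q$ which bound disks in $P$. Distinct boundary lines of $\wt Q$ lie in distinct boundary planes. So every lifted arc joins two distinct boundary planes.

Call the components of $\partial P$ \emph{rows} and those of $\partial Q$ \emph{columns}. Each row meets each column. The arcs cut $P$ and $Q$ into \emph{faces}. Distinct disk faces have disjoint interiors.

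A \emph{state} is an equivariant function $x$ from the lifted arcs to $[-\infty,\infty)$ such that $x(e)\le v$ whenever $e$ ends on $T_v$. That endpoint is \emph{high} if $x(e)=v$. A row or column is \emph{high} if all endpoints on it are high, and \emph{low} if none is. The \emph{label} of an arc $e$ is $x(e)$. The label of a lifted disk face is the least label of its arcs, and other faces have label $-\infty$.

Triangulate $P$ and $Q$ using the endpoints and midpoints of the arcs, a cone point in each disk face, and interior vertices in the other faces. Give an endpoint on $T_v$ the value $v$, and give each other vertex the label of its arc or face. This defines functions on the universal covers $\wt P$ and $\wt Q$. They have no peaks, since from each vertex of finite value a non-decreasing path leads to the boundary. We call the state \emph{legal} if they have no pits. This is a closed condition.

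Let $x$ be legal, and apply Lemma~\ref{index}(1). An extreme plateau with higher neighbors contains a high circle, and one with lower neighbors contains a low circle. So each of $P$ and $Q$ has a high or a low circle. A high circle of one surface cannot cross a low circle of the other. Hence
\begin{equation}\label{anchor}
\text{a high row or column excludes all low rows and columns.}
\end{equation}

Let $x_0(e)$ be the smaller of the values at the two ends of $e$. This state is legal, because each midpoint is adjacent to a boundary vertex of the same value. Reversing $\R$ exchanges high and low endpoints for $x_0$, so we may assume that $x_0$ has a high column. The legal states with a high column form a non-empty compact set. \emph{We fix a state $x$ which is minimal in this set for the pointwise order.}

By \eqref{anchor}, $Q$ has an extreme plateau with higher neighbors. A lift of it contains only one boundary line, lying in some $T_v$. The faces in this lift form an infinite strip $B$, invariant under the element $\rho$ which represents $r$ in the stabilizer of $T_v$. One side of $B$ is a lift of a high column. On the other side $\ell$, all labels and boundary values exceed $v$. The faces and interior arcs of $B$ have label $v$. The arcs ending on this column, and their translates, are called \emph{radial}. They cut $B$ into compact disks.

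An arc of finite label is \emph{grounded} if there is a sequence $e=e_0,\dots,e_n$ of lifted arcs such that $e_n$ has a high endpoint, and $e_{i+1}$ is an arc of least label in a disk face containing $e_i$. Let $Z\subset X$ be the union of $\partial X$, the grounded arcs, and the disk faces having a grounded arc of least label. All arcs of such a face are grounded, so $Z$ is a connected 2-complex. Its preimage $\wt Z$ contains $B$.

\begin{lemma}\label{triangular}
The arcs of $\wt Z$ have an invariant total order $\prec$ such that $x(e)<x(e')$ implies $e\prec e'$, with the following property. There is an equivariant family of finite chains $c(e)$, made of faces of $\wt Z$ of label $x(e)$, such that modulo $\partial\wt X$
\[\partial c(e)=\pm e+(\text{a combination of arcs }e'\succ e).\]
\end{lemma}

\begin{proof}
Let $\mathcal E$ be a set of representatives for the orbits of non-radial arcs of finite label. If it is empty, put $y=x$ and pass to the last paragraph. For $t$ in the standard simplex on $\mathcal E$, define a state $y$ by $y(e)=x(e)-\varepsilon t_e$ for $e\in\mathcal E$, keeping the labels of the other orbits. Take $\varepsilon>0$ so small that $x(e)<x(e')$ implies $y(e)<y(e')$ for arcs on a common disk face.

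Let $U_e$ be the set of $t$ for which $e$ is an interior arc of a disk $\Delta$ in $\wt P$ or $\wt Q$ such that:
\begin{itemize}
\item $\Delta$ is a union of faces, and its faces and interior arcs have $x$-label $x(e)$;
\item $y(e')>y(e)$ for each arc $e'$ in $\partial\Delta$.
\end{itemize}
This set is open. It misses the facet $t_e=0$, since otherwise $\Delta$ would contain a pit for $x$.

The sets $U_e$ cover the simplex. Indeed, $y$ has a high column, and so by minimality it has a pit. A lowest plateau in the pit is again a pit, and its faces form a disk $\Delta$. Its value is finite, because $x$ and $y$ equal $-\infty$ on the same arcs. By the choice of $\varepsilon$, the faces and interior arcs of $\Delta$ have one $x$-label. Some interior arc has $y<x$, as $x$ has no pit. Then $t\in U_e$ for the representative $e$ of this arc.

A partition of unity subordinate to the $U_e$ maps the simplex to itself and preserves each facet. Such a map is onto. So a preimage $t$ of the barycenter lies in every $U_e$, and we fix the corresponding $y$. Then $y<x$ on all non-radial arcs of finite label.

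Order the grounded arcs first by $x$ and then by $y$. Order the radial arcs of label $v$ by the position in $T_v$ of the lifted column on which they end, and then by their position along it. Break the remaining ties by any invariant order, which exists as $G$ is left-orderable. For a radial arc $e$ of $B$, let $c(e)$ be the part of $B$ between $e$ and the next radial arc. For a grounded $e\in\mathcal E$, let $c(e)$ be the part of $\Delta$ on one side of $e$. Its faces lie in $\wt Z$, because the interior arcs of $\Delta$ are grounded along with $e$. Extending equivariantly proves the lemma.
\end{proof}

\subsection{The level function}
Triangulate $X$ with $Z$ as a subcomplex. The level of a simplex of $\wt Z$ is the value of the boundary plane, or the label of the arc or face, whose interior contains it. Call the components of $X\setminus Z$ \emph{regions}. Since $Z$ is connected and $X\subset S^3$, each region is the interior of a compact manifold with connected boundary. If a region has bounded lifts, give each lift the least level in its frontier. Let $Y$ be the union of $Z$ and these regions. For now the other regions have level $-\infty$.

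By the definition of $Z$, the following holds for simplices of finite level.
\begin{itemize}
\item[(E)] A simplex of level $c$ is joined to $\partial\wt X$ by a path in $X_{\le c}$ of uniformly bounded length.
\end{itemize}
Moreover, each $T_v$ meets a grounded arc of level less than $v$, for example the upper end of a radial arc. So the path can be continued to a point of level less than $c$.

Call an interior triangle \emph{free} if it has the same level as exactly one of its two tetrahedra. Following the stars of the simplices along the path, we obtain:
\begin{itemize}
\item[(F)] each tetrahedron of finite level is joined to a free triangle through triangles and tetrahedra of its own level.
\end{itemize}

Consider the chain complex spanned by the simplices of finite level outside $\partial\wt X$, in which the boundary map retains only the faces of equal level. We call it the \emph{graded complex}. It consists of finitely generated free $\R G$-modules. Let $\beta_i$ be its $\ell^2$-Betti numbers, whose alternating sum is its Euler characteristic \cite{Lu}.

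\begin{lemma}\label{graded}
The levels on $\wt Y$ extend to a level function on $\wt X$ which satisfies \textup{(E)} and $H_2(X_{\ge c},X_{>c})=0$ for all $c$.
\end{lemma}

\begin{proof}
The graded complex of $Z$ can be computed from the arcs and faces. Lemmas~\ref{triangular} and~\ref{gram} show that it has $\beta_0=\beta_1=0$. This remains true for $Y$, since a region with connected boundary in $S^3$ has no homology relative to its boundary in degrees $0$ and $1$. By (F), $\beta_3=0$. Hence
\[0\le\beta_2=\chi(Y,\partial X)=\sum_V\chi(V),\]
where $V$ runs over the regions with unbounded lifts. No such $V$ is a ball, so $\chi(V)\le0$. Thus each $V$ is bounded by a torus. This torus is not parallel to $\partial X$, since $Z$ contains an essential arc, and $V$ does not lie in a ball. So $V$ is a solid torus whose core has infinite order in $G$.

Cut $V$ along a meridian disk, subdividing the triangulation if necessary. A lift of $V$ is a chain of balls $g^jA$ separated by disks $g^jD$, where $A$ lies between $D$ and $gD$. Let $a$ be the least level of a point of $\wt Z$ in the closure of $A$. Choosing the direction of the core suitably, we may assume $ga\ge a$. Give $A$ and $D$ the level $a$, and extend equivariantly. This is a level function. It satisfies (E) and (F), because $A$ is adjacent to a point of $\wt Z$ of level $a$.

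Relative to $Y$, the graded boundary of $A$ is $\pm D$ if $ga>a$, and $\pm(g-1)D$ if $ga=a$. In both cases the added part is $\ell^2$-acyclic. So the graded complex of $X$ has $\beta_0=\beta_1=0$. It has $\beta_3=0$ by (F), and $\chi(X,\partial X)=0$ gives $\beta_2=0$.

By (F), we can choose an equivariant forest joining every tetrahedron to a free triangle within its level. Cancel each tetrahedron against the first triangle on its path. This gives a chain homotopy equivalent complex without 3-chains. Its 2-cycles embed in the $\ell^2$-homology, and so vanish. Therefore the ordinary second homology of the graded complex is zero. Boundary planes are contractible, and so $H_2(X_{\ge c},X_{>c})=0$.
\end{proof}

\begin{lemma}\label{push}
For this level function, $H_1(X_{>v})=0$ for all $v$.
\end{lemma}

\begin{proof}
Since $\wt X$ is contractible, it suffices to show $H_2(\wt X,X_{>v})=0$. Suppose that a finite chain $z$ represents a non-zero class. Let $c^*\le v$ be the supremum of those $c$ for which the class is represented in $X_{\ge c}$. By Lemma~\ref{graded}, a representative in $X_{\ge c^*}$ could be pushed into $X_{>c^*}$, and its least level would exceed $c^*$. So it is enough to show that the supremum is attained.

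For $c<c^*$ there is a finite 3-chain $w$ with $z-\partial w$ supported in $X_{\ge c}$. We may assume that $w$ only involves tetrahedra of level less than $c$. Consider a triangle of level less than $c$ outside the support of $z$. The coefficient of $w$ does not change across it, and is zero next to it if it lies in $\partial\wt X$. By (E), $w$ is therefore supported in a bounded neighborhood of $z$ which does not depend on $c$. Only finitely many levels occur in this neighborhood. Take $c<c^*$ above all those which are less than $c^*$. Then $z-\partial w$ is supported in $X_{\ge c^*}$, as required.
\end{proof}

\subsection{Proof of Proposition~\ref{cusps}}
By equivariance we may take $T_v$ to be the plane meeting the strip $B$ in its column. Write $\mu=\mu_v$. Let $\delta$ be the component of $X_{>v}$ which contains the other side $\ell$ of $B$. It is invariant under $\rho$.

We first show that the components $\mu^j\delta$ are pairwise distinct. Otherwise $\delta$ is invariant under $J'=\langle\mu^j,\rho\rangle\cong\Z^2$ for some $j\ne0$. Since $H_1(\delta)=0$ by Lemma~\ref{push}, the map $H_2(\delta/J')\to H_2(J')=H_2(\wt X/J')$ is onto. So the class of the torus $T_v/J'$ is represented in $\delta/J'$. On the other hand, a grounded arc joins $T_v$ to another boundary plane within $X_{\le v}$. Its image has intersection number $\pm1$ with this class and misses $\delta/J'$. This is a contradiction.

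Next we extend $B$ within $\delta$. Let $\omega\ne0$ be a finitely supported cochain on the arcs of $\wt Z$ of level greater than $v$, and let $e$ be the $\prec$-largest arc in its support. Then $\omega(\partial c(e))\ne0$ by Lemma~\ref{triangular}. So the coboundary is injective on such cochains. Dually, modulo $\partial\wt X$, every locally finite 1-chain in $\wt Z\cap X_{>v}$ bounds a locally finite 2-chain there. Apply this to $\ell$ and keep the part in $\delta$. Together with $B$, it forms a locally finite 2-cycle $\widehat B$ of $(\wt X,\partial\wt X)$. This cycle is supported in $B\cup\delta$, and meets $T_v$ exactly in one lift of a column.

Now suppose that a path in $X_{>v}$ or in $X_{<v}$ joins a point to its image under $\mu^k$, where $k\ne0$. Its translates form a $\mu^k$-invariant line $m$. This line misses $\widehat B$, because $\delta$ is not $\mu^k$-invariant and $B\setminus\ell$ has level $v$.

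Join $T_v$ to $m$ by a path $p$. It meets finitely many components of $X_{>v}$, and each of them is carried to $\delta$ by at most one power of $\mu$. Also, only finitely many $\mu$-translates of $p$ meet $B$, since $B/\langle\rho\rangle$ is compact. Hence $\mu^{\pm jk}p$ miss $\widehat B$ for large $j$. Close up these two paths to a loop, using a segment of $m$ and a path in $T_v$. For large $j$ the path in $T_v$ crosses the lifted column algebraically once. So the loop has intersection number $\pm1$ with $\widehat B$. This is impossible, since $\wt X$ is simply connected. \qed

\appendix
\section{Two elementary lemmas}

\begin{proof}[Proof of Lemma~\ref{index}]
(1) Cap the boundary circles of $F$, and add each cap to the plateau containing its circle. Let $N_\kappa$ be a small regular neighborhood of the plateau $\kappa$. Mark each edge crossing $\partial N_\kappa$ according to whether it leads up or down, and let $s_\kappa$ be the number of changes of mark around $\partial N_\kappa$. The rest of the sphere is foliated by level arcs, and the Poincar\'e--Hopf formula gives
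\[2=\sum_\kappa\bigl(\chi(N_\kappa)-s_\kappa/2\bigr).\]
As $f$ is not constant, each term is at most $1$. A term is positive only if $N_\kappa$ is a disk and $s_\kappa=0$. Such a plateau contains a boundary circle, for otherwise it lifts to a pit or a peak. So it is extreme.

(2) We fill the pits and then cut the peaks. Put
\begin{align*}
f_1(p)&=\inf\{c: p\text{ lies in an unbounded component of }\{f\le c\}\},\\
f_2(p)&=\sup\{c: p\text{ lies in an unbounded component of }\{f_1\ge c\}\}.
\end{align*}
These functions are finite and equivariant, satisfy $f\le f_1$ and $f_2\le f_1$, and agree with $f$ on the boundary. By local finiteness the infimum and supremum are attained. Hence $f_1$ has no pit and $f_2$ has no peak.

The function $f_2$ has no pit either. Let $f_2(p)\le c$. If $f_1(p)\le c$, then $p$ lies in an unbounded component of $\{f_1\le c\}$, on which $f_2\le c$. Otherwise $f_2\le c$ on the whole component of $\{f_1>c\}$ containing $p$. This component is unbounded or is adjacent to $\{f_1\le c\}$.

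By (1), $f_2$ has two extreme plateaus. By hypothesis each contains exactly one boundary circle. The vertices adjacent to a lift of such a plateau give a $g$-invariant edge path $m$ on which $f_2>v$, or on which $f_2<v$.

In the first case $f_1>v$ on $m$. So the components of $\{f\le v\}$ meeting $m$ are bounded, and they form finitely many $\langle g\rangle$-orbits. Reroute $m$ around the outermost ones to get an invariant path on which $f>v$. In the second case, reroute $m$ in the same way around the bounded components of $\{f_1\ge v\}$. This gives an invariant path on which $f\le f_1<v$.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{gram}]
Let $w_e$ be the component of $u_e$ orthogonal to the closed span of the $u_{e'}$ with $e'>e$. Its coefficient at $e$ is $\pm1$, so $w_e\ne0$. The $w_e$ form an equivariant orthogonal family in the closed span of all the $u_e$. This span therefore has von Neumann dimension $|E/G|$, and so it is all of $\ell^2(E)$.
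\end{proof}

\end{document}
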